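# Infinite-dimensional families of circle actions on affine four-space, and nontrivial real forms of affine three-space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which linear $\mathbb C^*$-actions on $\mathbb A^4$ have a non-linear circle form. Whenever one exists, there are families of pairwise inequivalent forms with arbitrarily many parameters. The same construction gives nontrivial real forms of $\mathbb A^N$ for all $N\ge3$, non-linearizable periodic automorphisms of $\mathbb A^3_{\mathbb R}$, and non-linearizable actions of $S_3$ on $\mathbb A^3_{\mathbb C}$.

## 1. Introduction

Let $W_k$ be the $\mathbb C^*$-module with weights $(k,-k)$. A *circle form* on a $\mathbb C^*$-variety $Y$ is an antiregular involution $\mu$ with $\mu(\lambda y)=\bar\lambda^{-1}\mu(y)$. Two forms are *equivalent* if an equivariant automorphism conjugates one to the other. A circle form negates the tangent weights along the fixed locus. So the four-dimensional modules admitting one are exactly the $W_k\times W_n$ with $0\le k\le n$.

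### Previous results

**Circle forms.** Freudenburg and Moser-Jauslin [FM2] found a non-linear circle form on $W_2\times W_3$. Moser-Jauslin [MJ, Theorem 3.1] constructed forms $\mu_h$ on $W_2\times W_n$ for odd $n\ge3$, and classified them by $\mathbb R^{(n-1)/2}$ modulo a weighted action of $\mathbb R^*$. This gives two classes for $n=3$, and $(n-3)/2$ parameters in general. For weights $(1,2)$, the analogous form turns out to be linear [MJ, §6]. Dubouloz and Liendo [DL] redescribed these examples. I know of no larger families, and of no examples with other coprime weights.

**Forms of affine space.** Separable forms of $\mathbb A^2$ are trivial [Kam]. For $\mathbb A^3$, triviality is known under extra hypotheses [KoR, DGL]. The general question is listed as open in [G, §6].

**Finite groups.** Faithful actions of infinite reductive groups on $\mathbb A^3_{\mathbb C}$ are linearizable [KrR], and the finite case is left open there. The group $S_3$ acts non-linearizably on $\mathbb A^4_{\mathbb C}$ [FM1]. The recent counterexamples to cancellation [O, ADWW] give non-linearizable actions of tori and cyclic groups in dimensions at least five.

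### New results

Let $\mathcal F$ be the set of all finite subsets of the interval $(1,\infty)$. For $T\in\mathcal F$ put
$$p_T(z)=(z-i)\prod_{\tau\in T}(z-i\tau).$$
For $n\ge3$ put $e=1$, and for $n=2$ put $e=2$. In both cases put $d=ne-1\ge2$.

**Theorem A.** *Let $Y=W_k\times W_n$ with $0\le k\le n$.*

1. *If $k>0$ or $k=n=0$, then $Y$ has pairwise inequivalent non-linear circle forms $\mu_T$, $T\in\mathcal F$. Even the induced real forms of $Y/\!/\mathbb C^*$ are pairwise non-isomorphic.*
2. *If $0<k<n$, the real variety underlying each $\mu_T$ is the standard $\mathbb A^4_{\mathbb R}$. For coprime $k,n$, it is the subvariety*
$$p_T(|x|^2)\,u=v+x^{ke}\,\bar v^{\,d}$$
*of $\mathbb C^3=\mathbb R^6$, with the action $\lambda\cdot(x,u,v)=(\lambda^nx,\lambda^ku,\lambda^kv)$.*
3. *If $0=k<n$, every circle form on $Y$ is equivalent to the linear one.*

In particular, $W_2\times W_3$ and $W_1\times W_2$ each carry $r$-parameter families for every $r$. None of our forms is equivalent to any $\mu_h$ (Remark 1). For our forms, part 1 also answers the question on quotients in [MJ, §7.1].

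**Theorem B.** *For every $N\ge3$ there are pairwise non-isomorphic real varieties $X_T$, $T\in\mathcal F$, with $(X_T)_{\mathbb C}\cong\mathbb A^N_{\mathbb C}$. They admit no nontrivial $\mathbb G_a$-action over $\mathbb R$. In particular $X_T\not\cong\mathbb A^N_{\mathbb R}$.*

**Theorem C.** *Let $N\ge3$ and $n\ge3$. There are families, indexed by $\mathcal F$, of pairwise inequivalent non-linearizable faithful actions*

1. *of $\mathbb Z/n$ on $\mathbb A^N_{\mathbb R}$, all linearizable over $\mathbb C$;*
2. *of the dihedral group of order $2n$ on $\mathbb A^N_{\mathbb C}$.*

I do not classify all circle forms, and I do not determine the underlying real variety when $k=n>0$.

### Method

We fibre the quotient by surfaces with many complex automorphisms but few real ones. We then reglue along pairs of conjugate non-real fibres. Over $\mathbb C$, the Chinese remainder theorem undoes the regluing. Over $\mathbb R$, the reglued fibres are recovered as the non-reduced fibres of an associated graded ring.

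Passing to graded locally nilpotent derivations is Makar-Limanov's technique [ML]. The patching is in the spirit of [BCW], and the lifting of elementary automorphisms in §3 is a familiar device (compare [EMV]). For related rigidity of quotient singularities over non-closed fields, see [Kol].

We write LND for locally nilpotent derivation. We use three standard facts about a nonzero LND $\partial$ of a domain $E\supset\mathbb Q$; see [F, Chapter 1] and [V].

- The kernel is factorially closed: if $0\neq fg\in\ker\partial$, then $f,g\in\ker\partial$.
- Inverting the nonzero elements of $\ker\partial$ turns $E$ into a polynomial ring in one variable over $\operatorname{Frac}(\ker\partial)$.
- (Vasconcelos.) A derivation extending $\partial$ to a domain integral over $E$ is locally nilpotent.

## 2. The construction

We treat five models at once. Each consists of a polynomial ring $A$ over $\mathbb C$, a group $G$ acting linearly, an involution $\sigma:f\mapsto\bar f$ normalizing $G$, and an LND $D$ commuting with $G$. Each also has a polynomial subring $R=\mathbb C[z_1,\dots,z_m]\subset A^G$. We put $z=z_1\cdots z_m$.

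**(I)** Let $0<k<n$ be coprime. The group $G=\mathbb C^*$ acts on $A=\mathbb C[x,y,\alpha,\beta]$ with weights $(n,-n,k,-k)$. The involution is antilinear, with $\bar x=y$ and $\bar\alpha=\beta$. Put $m=1$, $z=xy$, and
$$(a,b,c)=(x^k\beta^n,\ y^k\alpha^n,\ \alpha\beta),\qquad P=z^kc^n,\qquad D=x^{ke}\beta^d\partial_\alpha .$$

**(II)** Take $A,G,\sigma$ as in (I), but with weights $(1,-1,1,-1)$. Put $m=1$, $n=2$, $z=xy+\alpha\beta$, and
$$(a,b,c)=(x\beta,\ y\alpha,\ \alpha\beta),\qquad P=c(z-c),\qquad D=a(x\partial_\alpha-\beta\partial_y).$$

**(III)** Let $A=\mathbb C[a,b,c,z_2,\dots,z_m]$ and $G=1$. The involution is antilinear, exchanges $a$ and $b$, and fixes the other variables. Put $n=2$, $z_1=ab+c^2$, and
$$P=z_1-c^2,\qquad D=a(a\partial_c-2c\,\partial_b).$$

**(IV)** Let $n\ge3$ and $A=R[\alpha,\beta]$. The group $G$ of $n$-th roots of unity acts on $(\alpha,\beta)$ with weights $(1,-1)$. The involution is antilinear, with $\bar z_j=z_j$ and $\bar\alpha=\beta$. Put
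$$(a,b,c)=(\beta^n,\ \alpha^n,\ \alpha\beta),\qquad P=c^n,\qquad D=\beta^d\partial_\alpha .$$

**(V)** This is the same as (IV), except that $\sigma$ is $\mathbb C$-*linear* and $\bar z_1=-z_1$. Thus $G$ and $\sigma$ generate a dihedral group of order $2n$.

In every model,
$$B:=A^G=R[a,b,c]/(ab-P(c)),\qquad \bar a=b,\qquad \bar c=c,$$
$$D(R)=0,\qquad Da=0,\qquad Dc=a^e.$$
The polynomial $P\in R[c]$ has degree $n$ and splits into linear factors over $R[\sqrt{z_1}]$. Its leading coefficient $\ell$ is $z^k$ or $\pm1$. If $n=2$, then $\sigma$ is antilinear and $\ell\in\{z,-1\}$.

Let $p\in\mathbb C[z]$ be coprime to $\bar p=\sigma(p)$. This forces $p(0)\neq0$. Every $p_T$ qualifies in every model. Put
$$A^\circ=A[1/(p\bar p)],\qquad \rho=\bar p^{\,d}/p,\qquad \phi=\exp(\rho D)\in\operatorname{Aut}_R(A^\circ),$$
and define subrings of $A^\circ$ by
$$A^+=\phi(A[1/\bar p]),\qquad A^-=\sigma(A^+),\qquad A_p=A^+\cap A^-,\qquad B_p=A_p^G .$$
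The ring $A_p$ is stable under $G$ and $\sigma$. For $p=1$ we get $A_1=A$.

**Proposition 1.** *There is a $G$-equivariant $R$-automorphism $\Phi$ of $A^\circ$ with $\Phi(A)=A_p$. Moreover $A_p[1/\bar p]=A^+$ and $A_p[1/p]=A^-$.*

*Proof.* The automorphism $\bar\phi=\sigma\phi\sigma$ preserves $A[1/\bar p]$ and maps $A[1/p]$ onto $A^-$. The algebra $A^-$ is finitely generated and $A^-[1/\bar p]=A^\circ$. Hence $\bar p^{\,r}\rho D$ preserves $A^-$ for some $r$.

Choose $\epsilon\in\mathbb C[z]$ with $\epsilon\equiv1\pmod p$ and $\epsilon\equiv0\pmod{\bar p^{\,r}}$. Then $\psi=\exp(\epsilon\rho D)$ maps $A^-$ onto itself. Also $\psi=\phi\circ\exp((\epsilon-1)\rho D)$ with $(\epsilon-1)\rho\in\mathbb C[z]$, so $\psi(A[1/\bar p])=A^+$.

Thus $\Phi=\psi\bar\phi$ maps $A[1/\bar p]$ onto $A^+$ and $A[1/p]$ onto $A^-$. Since $A=A[1/p]\cap A[1/\bar p]$, all the claims follow. ∎

So $A_p$ is a polynomial ring with the same linear $G$-action as $A$. Only the involution has changed.

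## 3. The underlying real variety

In model (I), put $S=\mathbb C[x,y]$ and $\chi=x^{ke}$. In model (IV), put $S=R$ and $\chi=1$.

**Proposition 2.** *In models (I) and (IV), $A_p$ is generated over $S$ by elements $u,\bar u,v,\bar v$, subject only to the relation $pu=v+\chi\bar v^{\,d}$ and its conjugate. The ring $A_p^\sigma$ is a polynomial ring over $\mathbb R$.*

*Proof.* Put $v=p\alpha$, $g=v+\chi\bar v^{\,d}$ and $u=\phi(\alpha)=g/p$. The algebra with the stated presentation becomes $S[1/\bar p][u,\beta]=A^+$ when $\bar p$ is inverted. It becomes $A^-$ when $p$ is inverted. Since $p$ and $\bar p$ are comaximal, this algebra is $A_p$.

Write $v=\xi+i\eta$ with $\xi,\eta$ fixed by $\sigma$, and put $E=S[\xi,\eta]$. By an *elementary move* on a pair we mean adding to one entry a power of the other, multiplied by an element of $S$.

The pair $(v,i\bar v/2)$ is obtained from $(\xi,\eta)$ by a matrix in $SL_2(\mathbb C)$, hence by elementary moves. One more move gives $(g,i\bar v/2)$.

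Choose $\epsilon\in\mathbb C[z]$ with $\epsilon\equiv1\pmod p$ and $\epsilon\equiv0\pmod{\bar p}$. In each move, replace the coefficient $f\in S$ by $\epsilon f+\bar\epsilon\bar f$. This element is $\sigma$-fixed and congruent to $f$ modulo $p$. The new moves produce $\sigma$-fixed elements $F_1,F_2$ with $E=S[F_1,F_2]$ and $F_1\equiv g\pmod{pE}$. Conjugating gives $F_1\equiv\bar g\pmod{\bar pE}$. Therefore
$$A_p=E[g/p,\ \bar g/\bar p]=E[F_1/p,\ F_1/\bar p]=S[F_1/(p\bar p),\ F_2].$$
Both of the last generators are $\sigma$-fixed, and $S^\sigma$ is a real polynomial ring. ∎

## 4. The associated graded ring

Let $K=\operatorname{Frac}R$ and
$$B_K=K\otimes_RB=K\otimes_RB_p\subset K[a^{\pm1},c].$$
Embed this ring in $K[s^{\pm1},t]$ by $a=s^n$ and $c=st$. Let $\deg$ be the total degree in $s,t$, and let $\hat f$ be the top homogeneous part of $f$. Then $\hat b=\ell t^n$.

For an $R$-subalgebra $E\subset B_K$, let $\hat E$ be the additive span of the leading forms of its elements. This is the associated graded ring of $E$.

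The elements
$$a^hc^j\quad(h,j\ge0),\qquad b^hc^j\quad(h\ge1,\ j\ge0)\tag{1}$$
form an $R$-basis of $B$. Up to powers of $\ell$, their leading forms are the monomials
$$s^Ht^J,\qquad H,J\ge0,\quad H\equiv J\pmod n,\tag{2}$$
each occurring once. This has the following consequences.

- $C:=\widehat{B_K}$ is the ring of invariants in $K[s,t]$ of the $n$-th roots of unity, acting with weights $(1,-1)$.
- $\hat B\cong R[a,\hat b,c]/(a\hat b-\ell c^n)$.
- Every element of $B_K\setminus K$ has positive degree. Also $K\cap B_p=\Phi(K\cap B)=R$. Hence $R$ is algebraically closed in $B_p$.
- $\sigma$ preserves degrees. It induces an involution of $C$ which preserves $\hat B_p$, fixes $c$, and exchanges $a$ and $\hat b$.

The next lemma is the main computation.

**Lemma 3.** *Let $w$ be a root of $p\bar p$, and let $I\subsetneq R$ be an ideal containing $z-w$. Then $\hat B_p/I\hat B_p$ is nonzero, and all its local rings are non-reduced.*

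*Proof.* Applying $\sigma$ if necessary, assume $p(w)=0$. Put
$$R'=R[1/(z\bar p)][\sqrt{z_1}],\qquad \pi=1/\rho\in R',\qquad B'=R'\otimes_RB_p.$$
The ring $R'$ is free of rank two over a localization of $R$. So, with the degree extended in the obvious way, $\widehat{B'}=R'\otimes_R\hat B_p$. By Proposition 1,
$$B'=R'[a,b',c']\subset R'[a^{\pm1},c'],\qquad c'=c+a^e/\pi,\qquad b'=P(c')/a.$$
Write $P=\ell\prod_{\iota=1}^n(c-\gamma_\iota)$ with $\gamma_\iota\in R'$, and note that $\ell$ is a unit of $R'$. Put
$$t_1=\pi t,\qquad t_2=s^d/\pi.$$
Since $\deg a^e=d+1>2$, the leading forms of $\pi c$ and $c'$ are $st_1$ and $st_2$.

*Step 1: some elements of $B'$.* Consider the triples $(h,j,l)$ with
$$0\le h<d,\qquad j,l\ge0,\qquad \nu:=(j+l-h)/n\in\mathbb Z.$$
For each triple, choose a list $\delta_1,\dots,\delta_{j+l}$ of roots of $P$. If $\nu>0$, require it to contain $\nu$ disjoint copies of the list $\gamma_1,\dots,\gamma_n$. This is possible because $j+l\ge n\nu$. Define
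$$M_{hjl}=a^{-\nu}\prod_{\iota\le j}\pi(c-\delta_\iota)\prod_{\iota>j}(c'-\delta_\iota).$$
We have
$$\pi(c-\delta)=\pi(c'-\delta)-a^e.\tag{3}$$
So all the factors other than $a^{-\nu}$ lie in $R'[a,c']$. The product of the $n$ factors belonging to one copy of $\gamma_1,\dots,\gamma_n$ lies in $R'P(c')+aR'[a,c']\subset aB'$. Hence $M_{hjl}\in B'$. Its leading form is
$$\hat M_{hjl}=s^ht_1^jt_2^l=\pi^{j-l}s^{h+dl}t^j.$$

*Step 2: these elements form an $R'$-basis.* Since $d\equiv-1\pmod n$, the monomials $s^{h+dl}t^j$ run through (2) exactly once. Compare with (1) and use induction on the degree. It follows that the $M_{hjl}$ form an $R'[1/\pi]$-basis of $B'[1/\pi]=R'[1/\pi]\otimes_RB$.

Now reduce modulo $\pi$ in $R'[a^{\pm1},c']$. By (3),
$$M_{hjl}\equiv\pm\,a^{ej-\nu}\cdot(\text{a monic polynomial of degree }l\text{ in }c').$$
We have $n(ej-\nu)=h+dj-l$ with $0\le h<d$. So the pair $(ej-\nu,l)$ determines $(h,j,l)$, and the reductions are linearly independent over $R'/\pi R'$.

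Consequently, if an $R'$-linear combination of the $M_{hjl}$ lies in $\pi B'$, all its coefficients are divisible by $\pi$. No powers of $\pi$ are therefore needed as denominators when expanding an element of $B'$. So the $M_{hjl}$ form an $R'$-basis of $B'$.

*Step 3: the fibre.* The leading forms $\hat M_{hjl}$ are linearly independent, so they form an $R'$-basis of $\widehat{B'}$. They are part of the basis $\{s^ht_1^jt_2^l: 0\le h<d\}$ of the ring
$$R'[s,t_1,t_2]/(s^d-\pi t_2).$$
Thus $\widehat{B'}$ is a subring of this ring and an $R'$-module direct summand of it.

Modulo $I$, the element $z\bar p$ is a unit and $\pi=0$. In particular $R'/IR'$ is free of rank two over $R/I$. We obtain injections
$$\hat B_p/I\hat B_p\ \hookrightarrow\ \widehat{B'}/I\widehat{B'}\ \hookrightarrow\ (R'/IR')[s,t_1,t_2]/(s^d).$$

Since $\pi c\in B_p[1/\bar p]$, the class of $st_1$ belongs to the ring on the left. It is nilpotent. Its annihilator in the ring on the right is $(s^{d-1})$, which is a nilpotent ideal because $d\ge2$. Its annihilator on the left is therefore contained in every prime ideal. So $st_1$ is a nonzero nilpotent in every local ring. ∎

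## 5. Locally nilpotent derivations

**Lemma 4.** *If $p$ is nonconstant, every LND $\partial$ of $\hat B_p$ vanishes on $R$.*

*Proof.* Suppose $\partial z\ne0$. Inverting the nonzero elements of $\ker\partial$ gives a polynomial ring $F[X]$ over a field. In it, $z$ is a polynomial of some degree $r\ge1$.

For each root $w$ of $p\bar p$, the ring $F[X]/(z-w)$ is a localization of $\hat B_p/(z-w)$. By Lemma 3, every irreducible factor of $z-w$ in $F[X]$ is multiple. So $\gcd(z-w,\,dz/dX)$ has degree at least $r/2$.

There are at least two distinct roots $w$, and the corresponding gcds are coprime. This contradicts $\deg_X(dz/dX)=r-1$. Hence $\partial z=0$, and factorial closedness gives $\partial z_j=0$ for all $j$. ∎

**Lemma 5.** *Let $f\in C$ be homogeneous of positive degree and killed by a nonzero $K$-linear LND of $C$. Then $f$ and $\bar f$ are algebraically independent over $K$.*

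*Proof.* The finite map $\operatorname{Spec}K[s,t]\to\operatorname{Spec}C$ is étale away from the origin. So the derivation lifts to the punctured plane, and hence to $K[s,t]$. The lift is locally nilpotent by Vasconcelos' theorem.

Over an algebraic closure of $K$, the lift kills every linear factor of $f$. It cannot kill two independent linear forms. Hence $f$ is a scalar multiple of a power of one linear form $L$. In characteristic zero, $L$ can be taken over $K$.

Suppose $n\ge3$. Since $f$ is invariant, $L$ is an eigenvector for the $n$-th roots of unity, so it is proportional to $s$ or $t$. Then $f$ and $\bar f$ are, in some order, scalar multiples of $a^j$ and $\hat b^{\,j}$. These are algebraically independent.

Suppose $n=2$ and that $f,\bar f$ are dependent. They are homogeneous of the same degree, so $\bar f/f$ is algebraic over $K$. Then $\overline{L^2}/L^2$ is also algebraic over $K$, and so lies in $K$. This excludes $L\in Ks$ and $L\in Kt$. We may therefore take $L=s+\omega t$ with $\omega\in K^*$, and then
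$$L^2=a+2\omega c+\frac{\omega^2}{\ell}\hat b,\qquad \overline{L^2}=\frac{\bar\omega^2}{\ell}a+2\bar\omega c+\hat b .$$
Proportionality gives $\ell=\omega\bar\omega$. But $\omega\bar\omega\ge0$ wherever it is defined on $\mathbb R^m$, whereas $\ell\in\{z,-1\}$. This is a contradiction. ∎

**Lemma 6.** *Let $E$ be $B_p$ or $B_K$, and let $\partial$ be a nonzero LND of $E$. Then $\hat E$ has a nonzero LND which kills $\hat f$ for every $f\in\ker\partial$.*

*Proof.* Extend $\partial$ to a derivation of $B_K$. Expand $f$ in the basis (1) and apply the chain rule in $z_1,\dots,z_m,a,b,c$. This shows that $\deg\partial f-\deg f$ is bounded above. Let $r$ be its maximum on $E\setminus\{0\}$.

Sending $\hat f$ to the component of $\partial f$ of degree $\deg f+r$ defines a derivation $\hat\partial$ of $\hat E$. It is nonzero by the choice of $r$. Moreover $\hat\partial^{\,j}\hat f$ is the component of $\partial^jf$ of degree $\deg f+jr$. Both remaining claims follow. ∎

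**Proposition 7.** *Let $p$ be nonconstant. If $f\in B_p$ is fixed by $\sigma$ and killed by a nonzero LND of $B_p$, then $f\in R$.*

The derivation need not commute with $\sigma$.

*Proof.* By Lemma 6, a nonzero LND of $\hat B_p$ kills $\hat f$. By Lemma 4, it extends to a nonzero $K$-linear LND of $K\otimes_R\hat B_p=C$. Since $\hat f$ is fixed by $\sigma$, Lemma 5 shows that it cannot have positive degree. So $f\in K\cap B_p=R$. ∎

## 6. Distinguishing the forms

**Proposition 8.** *Let $p,q\in\mathbb C[z]$ be coprime to $\bar p,\bar q$ respectively, with $p$ nonconstant. Suppose there is a $\mathbb C$-algebra isomorphism $\theta:B_q\to B_p$ commuting with $\sigma$. Then an affine bijection of $\mathbb C$ maps the roots of $p\bar p$ onto the roots of $q\bar q$.*

*In particular, $q$ is nonconstant. If $p=p_T$ and $q=p_{T'}$, then $T=T'$.*

*Proof. Step 1: $\theta(R)=R$.* By Proposition 1, $B_q$ has a nonzero $R$-linear LND, namely a conjugate of $D$. Each $z_j^2$ is fixed by $\sigma$, so Proposition 7 gives $\theta(z_j)^2\in R$. Since $R$ is algebraically closed in $B_p$, we get $\theta(R)\subset R$.

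The ring $\theta(R)$ is also algebraically closed in $B_p$, and it has transcendence degree $m$. So $\theta(R)=R$.

*Step 2: $\theta$ preserves degrees.* By Step 1, $\theta$ extends to an automorphism of $B_K$ preserving $K$. The images $a_1,b_1,c_1$ of $a,b,c$ have positive degree. Since $b_1=\bar a_1$, we can write $\deg a_1=\deg b_1=rn$ with $r>0$ rational.

The $K$-linear LND $\theta D\theta^{-1}$ kills $a_1$. By Lemmas 6 and 5, $\hat a_1$ and $\hat b_1$ are algebraically independent over $K$. The relation $ab=P(c)$ gives
$$\hat a_1\hat b_1=\theta(\ell)\,\hat c_1^{\,n}.$$
So $\deg c_1=2r$, and $\hat a_1,\hat c_1$ are algebraically independent over $K$.

Up to factors in $K^*$, the images of the basis elements (1) now have distinct Laurent monomials in $\hat a_1,\hat c_1$ as leading forms. No cancellation can occur among them, so $\deg\theta(f)=r\deg f$ for all $f\in B_K$. Since $\theta$ is bijective, comparing the least positive degrees gives $r=1$.

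*Step 3: recovering the roots.* By Step 2, $\theta$ induces an isomorphism $\hat B_q\to\hat B_p$ extending $\theta|_R$.

Let $\mathfrak m\subset R$ be a maximal ideal. If $p\bar p\notin\mathfrak m$, then
$$\hat B_p/\mathfrak m\hat B_p=\hat B/\mathfrak m\hat B\cong\mathbb C[a,\hat b,c]/(a\hat b-\ell(\mathfrak m)c^n).$$
This ring is reduced, even when $\ell(\mathfrak m)=0$. If $p\bar p\in\mathfrak m$, the fibre is non-reduced by Lemma 3. The same holds for $q$.

Hence $\theta(q\bar q)$ and $p\bar p$ have the same zero set in $\operatorname{Spec}R$. The polynomials $z-w$ with $w\ne0$ are irreducible in $R$. So $\theta(z-w')=\lambda(z-w)$ for some roots $w$ of $p\bar p$ and $w'$ of $q\bar q$, and some $\lambda\in\mathbb C^*$. Thus $\theta(z)=\lambda z+\kappa$, and this affine map carries the first root set onto the second.

For $p_T$ the root set is $\pm i(\{1\}\cup T)$. It has barycentre $0$ and least modulus $1$. For $p=p_T$ and $q=p_{T'}$ we therefore get $\kappa=0$ and $|\lambda|=1$, and so $T=T'$. ∎

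**Corollary 9.** *In each model, the algebras $A_{p_T}$ with their actions of $G$ and $\sigma$ are pairwise non-isomorphic, and none is linearizable.*

*Proof.* An isomorphism restricts to the $G$-invariants, so Proposition 8 gives the first claim.

The varieties $\operatorname{Spec}A_p$ and $\operatorname{Spec}A$ share the invariant open set $\operatorname{Spec}A^\circ$. It contains the origin of $\operatorname{Spec}A$, which is fixed by $G$ and $\sigma$. A linear action is isomorphic to its tangent representation at any fixed point. So linearizability would give an isomorphism $A_1\cong A_p$ compatible with $G$ and $\sigma$. Proposition 8 excludes this. ∎

## 7. Proofs of the theorems

**Proof of Theorem B.** Use model (III) with $m=N-2$, and put $X_T=\operatorname{Spec}A_{p_T}^\sigma$. By Proposition 1, these are real forms of $\mathbb A^N$. By Corollary 9, they are pairwise non-isomorphic.

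The kernel of a nonzero LND of $A_{p_T}^\sigma$ would have transcendence degree $N-1$. By Proposition 7 it would lie in $R$, which has transcendence degree $N-2$. So no such LND exists. ∎

**Proof of Theorem C.** Take $m=N-2$. For part 1, use model (IV) with Propositions 1 and 2 and Corollary 9. For part 2, use model (V) with Proposition 1 and Corollary 9. ∎

**Proof of Theorem A.** On the coordinate ring, a circle form is an antilinear involution exchanging opposite weight spaces. So dividing the weights by a common factor changes nothing.

For $0<k<n$ use model (I), and for $0<k=n$ use model (II). Proposition 1 gives the circle forms $\Phi^{-1}\sigma\Phi$ on $Y$. Corollary 9 shows that they are non-linear and pairwise inequivalent. Proposition 8 distinguishes their quotients. The case $k=n=0$ is Theorem B with $N=4$. This proves part 1. Part 2 is Proposition 2.

For part 3, let $x,y$ have weights $\pm n$, and let $\alpha,\beta$ have weight $0$. The invariant ring is $B=\mathbb C[xy,\alpha,\beta]$. Any circle form $\sigma$ exchanges the weight spaces $xB$ and $yB$, so $\sigma(x)\in\mathbb C^*y$. Rescale $y$ so that $\sigma(x)=y$, and put $z=xy$.

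Then $B^\sigma$ is a finitely generated domain over $\mathbb R[z]$ whose complexification is $\mathbb C[z][\alpha,\beta]$. We apply three known results.

- Forms of the affine plane over a field of characteristic zero are trivial [Kam]. So all fibres of $B^\sigma$ over $\mathbb R[z]$ are affine planes.
- A finitely generated domain over a discrete valuation ring containing $\mathbb Q$, whose two fibres are affine planes, is a polynomial ring [S].
- A finitely presented, locally polynomial algebra is the symmetric algebra of a projective module [BCW].

Hence $B^\sigma=\mathbb R[z,f_1,f_2]$ for some $f_1,f_2$. In the coordinates $x,y,f_1,f_2$, the form $\sigma$ is the linear one. ∎

## 8. Remarks

**1. The forms differ from those of [MJ].** Consider model (I) with $k=2$. Each $\mu_h$ fixes $\alpha\beta$. This function is killed by the equivariant LND $\alpha^ny\,\partial_x$, which is nonzero on $B$. By Proposition 7, an equivalence with $\mu_T$ would send $\alpha\beta$ into $\mathbb C[xy]$. Since $A_p$ is a polynomial ring over $\mathbb C[x,y]$, the image of $\alpha$ would lie in $\mathbb C[x,y]$. That ring has no nonzero element of weight $2$, because $n\ge3$.

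**2. There is no topological obstruction.** In models (I)–(IV), every real point lies in the common open set $p\bar p\ne0$. So all the real examples are equivariantly birationally diffeomorphic to their linear models.

**3. An explicit automorphism.** Model (IV) with $m=1$, $n=4$ and $p=z-i$ is the real threefold
$$(z-i)u=v+\bar v^{\,3},\qquad (z,u,v)\in\mathbb R\times\mathbb C^2,$$
with the automorphism $(z,u,v)\mapsto(z,iu,iv)$. Write $v=\xi+i\eta$. As in Proposition 2, a system of coordinates is given by $z$ and
$$X=\xi-z\eta,\qquad Y=\frac{\eta-\frac z2(X+X^3)}{1+z^2}.$$
In these coordinates the automorphism is $(z,X,Y)\mapsto(z,X',Y')$, where
$$\eta=(1+z^2)Y+\tfrac z2(X+X^3),\qquad X'=-zX-(1+z^2)\eta,\qquad Y'=\frac{X+z\eta-\frac z2(X'+X'^3)}{1+z^2}.$$
The last division is exact. This is a polynomial automorphism of $\mathbb A^3_{\mathbb Q}$ of order four which is linearizable over $\mathbb C$ but not over $\mathbb R$.
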